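\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\RM}{\mathbb R}
\newcommand{\MM}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Nonlinear Stability and Long-Time Validity of Modulation Theory for Periodic Waves of the Generalized Korteweg--de Vries Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nonlinear dynamics on the line near a periodic traveling wave, of any amplitude, of the generalized Korteweg--de Vries equation. We assume only that the Whitham system is strictly hyperbolic at the wave and that a standard condition for co-periodic stability holds. We prove that every smooth perturbation of size $\delta$ in $H^1$ remains of size $\delta$, up to a modulation of phase, for times of order $\delta^{-2}$. On this time scale, and without any preparation of the data, the solution is described along the three Whitham characteristics by three decoupled Korteweg--de Vries equations. For modulations of length $\eps^{-1}$ and amplitude $\eps^2$ the approximation holds in the energy norm up to time $\tau_0\eps^{-3}$, with $\tau_0$ arbitrary. Integrability is not used, and the energy is indefinite. The proof rests on an explicit virial identity, which separates the velocities of waves of positive and negative energy, and on an interaction functional of Glimm type.
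\end{abstract}

\section{Introduction}

Modulation theory describes a disturbed periodic wave train by letting the parameters of the wave vary slowly in space and time. In this paper we consider the generalized Korteweg--de Vries (gKdV) equation
\begin{equation}\label{gkdv}
u_t=u_{xxx}+f(u)_x,\qquad x\in\RM,
\end{equation}
with $f$ smooth. Its periodic waves depend on three parameters, which formally obey a first order system of conservation laws going back to Whitham \cite{W}. Johnson and Zumbrun \cite{JZ}, building on Bronski and Johnson \cite{BJ}, proved that the characteristic speeds of this system are the slopes at the origin of the spectral curves of the linearized operator. They left open whether the theory describes actual solutions, either in the limit of slow modulation or for large times. Our subject is the large-time question.

For dissipative equations the corresponding nonlinear theory is well developed; see \cite{JNRZ}, from which we take the notion of stability up to a modulation of phase. For \eqref{gkdv} the large-time theory is mostly linear. Rodrigues \cite{R} showed that the linearized flow about a cnoidal wave of KdV is bounded in this sense, and is governed by a third order dispersive correction of the Whitham system. Audiard, Rodrigues and Sun \cite{ARS} extended this to gKdV waves satisfying a list of spectral conditions, which they checked at small amplitude. Recently Bukieda and de Rijk \cite{BdR} proved nonlinear stability of cnoidal waves for all time, using a higher conserved quantity of KdV with semidefinite second variation. They point out that no such quantity is available for gKdV, and they list the nonlinear validity of the higher order Whitham system as an open problem, even for KdV. That long modulations should obey KdV equations was derived formally by Bridges \cite{Br}. The rigorous approximation results known to us \cite{DS,BKZ,CDS,CR,BDS} concern plane waves, which reduce to constant states, or small waves in a periodic medium.

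The main difficulty is that the Hamiltonian has infinitely many directions of each sign, while the nonlinearity is quadratic. Waves of opposite energy can grow together through three-wave resonances, which a normal form cannot remove. A direct Gronwall argument for a perturbation of size $\delta$ stops at times of order $\delta^{-1}$, long before nonlinear modulation effects appear.

The purpose of this paper is to reach the time scale of these effects. We fix a wave satisfying two finite-dimensional conditions, (H1) and (H2) below, which involve only its Whitham system. They are open conditions, and they hold at every amplitude when $f'''\le0$ and $f$ is not affine on the range of the wave. We prove three theorems.

Theorem \ref{t:stab} states that any smooth perturbation of size $\delta$ in $H^1$ stays of size $\delta$, up to phase modulation, for $0\le t\le c\delta^{-2}$. No weights are imposed on the data, and the initial phase need not be bounded.

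Theorem \ref{t:kdv} identifies the dynamics on this interval. Put $\delta=\eps^{3/2}$. Near the $j$th Whitham characteristic $x=s_jt$, the solution is a periodic wave whose parameters are displaced along the $j$th eigenvector by $\eps^2A_j(\eps(x-s_jt),\eps^3t)+o(\eps^2)$, where
\begin{equation}\label{kdv}
\partial_\tau A_j+\Gamma_jA_j\partial_XA_j=\beta_j\partial_X^3A_j,\qquad j=1,2,3.
\end{equation}
Here $\Gamma_j$ is the coefficient of genuine nonlinearity of the Whitham system, and the dispersion coefficient $\beta_j$ is shown never to vanish. The data are arbitrary and may excite all Bloch modes.

Theorem \ref{t:long} treats data that consist of long modulations to leading order. It shows that \eqref{kdv} is then accurate on the whole line, in $H^1$, for $t\le\tau_0\eps^{-3}$ with any $\tau_0$. The modulations therefore steepen, disperse and form solitons as \eqref{kdv} predicts. This time is longer by a factor $\eps^{-2}$ than the usual Whitham time $\eps^{-1}$, and it goes beyond the breaking time of the first order system.

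The key fact is that all linear waves of positive energy travel faster than all linear waves of negative energy. We obtain this from an explicit virial identity, in the tradition of Kato \cite{K1} and Martel \cite{M}. Since the two kinds of waves cross each other only once, their total interaction is controlled by a potential like that of Glimm \cite{G}, with energy in place of total variation. Interaction functionals for dispersive equations in one dimension are due to Planchon and Vega \cite{PV}, and we follow Ifrim and Tataru \cite{IT} in working with density--flux identities. Loss of derivatives is avoided by a relative energy in the sense of Dafermos \cite{D}. The limit \eqref{kdv} is then obtained by compactness, an approach used for plane waves in \cite{CR}.

The plan is as follows. Section \ref{s:waves} introduces the Whitham system, the hypotheses and the modulated coordinates. Section \ref{s:floquet} contains the linear tools. Section \ref{s:stab} proves nonlinear stability, and Section \ref{s:slow} the two approximation theorems. We end with some open problems.

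\section{Periodic Waves and Modulated Coordinates}\label{s:waves}

Let $W(u)=\int_0^uf-E-au-\frac c2u^2$. In the frame $x+ct$, equation \eqref{gkdv} reads
\begin{equation}\label{eq}
u_t=m_x,\qquad m=u_{xx}+W'(u).
\end{equation}
We fix a nonconstant stationary wave $U$ of minimal period $T$ and range $I=[u_-,u_+]$, and write
\[
p=U',\qquad q=W''(U),\qquad \tfrac12p^2+W(U)=0.
\]
The zeros of $p$, called turning points, are simple, and $U$ is even about each of them. The mean over a period is denoted by $\av{\cdot}$.

Let $\cP$ be the space of real polynomials of degree at most two, and put $Z=\frac12u_x^2+W(u)$. For small $h\in\cP$, the equation $Z=h(u)$ defines the neighboring periodic waves. They satisfy $m=h'(u)$ and move with velocity $-h''$. Their action is $\Theta(h)=\oint\sqrt{2(h-W)}\,du$, and $\Theta'(h)[k]$ is the integral of $k(u)$ over a period. Moreover
\[
\Theta''(0)[k,h]=\ell(kh),\qquad \ell(\varphi):=-\,\mathrm{f.p.}\!\int_0^T\frac{\varphi(U)}{p^2}\,dx,
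\]
where f.p.\ is the Hadamard finite part. Note that
\begin{equation}\label{sign}
\ell(\varphi)<0\quad\text{if }\varphi\ge0\text{ on }I,\quad\varphi(u_\pm)=0,\quad\varphi\not\equiv0.
\end{equation}

For $k\in\cP$, solutions of \eqref{eq} satisfy $\partial_tk(u)=\partial_x(k'(u)m-k''Z)$. Averaging these laws, in a coordinate $n$ that counts crests, gives the Whitham system
\begin{equation}\label{whitham}
\partial_t\Theta'(h)[k]=\partial_n\Phi(k,h)\quad(k\in\cP),\qquad \Phi(k,h):=k'h'-k''h-kh''.
\end{equation}
The expression $\Phi(k,h)$ is a constant, and $\Phi(h,h)$ is the discriminant of $h$. The choices $k=1,u,u^2$ give the system of \cite{JZ} in Lagrangian form; compare \cite{BNR}. Its characteristic speeds at $U$, measured in $x$, and its eigenvectors are given by
\begin{equation}\label{char}
s_j\,\ell(kh_j)+T\Phi(k,h_j)=0\qquad\text{for all }k\in\cP.
\end{equation}
Throughout we assume:
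\begin{itemize}
\item[(H1)] $\Theta''(0)$ is nondegenerate and has exactly one negative eigenvalue.
\item[(H2)] The speeds $s_1,s_2,s_3$ are real and distinct.
\end{itemize}
Condition (H1) is a criterion for co-periodic stability \cite{BMR}. In the notation of \cite{JZ} one has $\det\Theta''(0)=-2\{T,M,P\}_{a,E,c}$, so (H1) holds when $\{T,M,P\}_{a,E,c}>0$ and $T_E>0$. The coefficient in \eqref{kdv} is the derivative of the $j$th speed along $h_j$, namely
\[
\Gamma_j=-s_j\,\Theta'''(0)[h_j,h_j,h_j]/\ell(h_j^2).
\]

\begin{lemma}\label{l:h}
The eigenvectors can be labeled and normalized so that $h_1,h_2>0$ on $I$,
\[
\Phi(h_1,h_1)=\Phi(h_3,h_3)=1,\qquad\Phi(h_2,h_2)=-1,\qquad s_1,s_2>0>s_3.
\]
\end{lemma}

\begin{proof}
The eigenvectors are orthogonal for both forms in \eqref{char}. Exactly one of them, $h_1$, has $\ell(h_1^2)<0$, and $\Theta''(0)$ is positive definite on $h_1^\perp$. For affine functions $L_1,L_2$ with Wronskian $\pm1$, the polynomials
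\begin{equation}\label{basis}
L_1L_2,\qquad\tfrac12(L_1^2+L_2^2),\qquad\tfrac12(L_1^2-L_2^2)
\end{equation}
are $\Phi$-orthogonal, with discriminants $1,-1,1$. The square of the second is the sum of the squares of the other two. Any polynomial of negative discriminant is a multiple of the second for some $L_1,L_2$, so $h_1$ cannot have negative discriminant.

We may thus take $h_1=L_1L_2$, and $h_1^\perp$ is spanned by $L_1^2,L_2^2$. Rescale so that $\ell(L_1^4)=\ell(L_2^4)=A$, and let $B=\ell(L_1^2L_2^2)$. Then $A>-B>0$, the basis \eqref{basis} is $h_1,h_2,h_3$, and \eqref{char} gives the signs of the speeds.

Write $(u_+-u)(u-u_-)=b_1L_1^2+b_0L_1L_2+b_2L_2^2$. Multiplying by $L_1^2$ and by $L_2^2$ and using \eqref{sign}, we get $b_1A+b_2B<0$ and $b_1B+b_2A<0$. Hence $b_1,b_2<0$, and neither $L_1$ nor $L_2$ can vanish on $I$.
\end{proof}

The next observation supplies non-integrable examples of every amplitude.

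\begin{proposition}\label{p:ex}
If $f'''\le0$ on $I$ and $f$ is not affine on $I$, then {\rm(H1)} and {\rm(H2)} hold.
\end{proposition}

\begin{proof}
Write $-2W=bG$ with $b=(u_+-u)(u-u_-)$. Then $G>0$ on $I$. It is concave, since $G''$ is a positive multiple of a fourth divided difference of $W$. Two integrations by parts give
\[
\ell(\varphi)=\frac8{(u_+-u_-)^2}\int_I(\varphi G^{-3/2})''\sqrt b\,du.
\]
For affine $L\ne0$ the function $L^2/G^{3/4}$ is convex. It is not constant, since that would force $G$ to be constant and $f$ to be affine. So its square is convex and not affine, and $\ell(L^4)>0$.

A positive binary quartic is a product of two definite quadratics, which can be diagonalized together. Hence for suitable $L_1,L_2$ we have $\ell((xL_1+yL_2)^4)=Ax^4+6Bx^2y^2+Ay^4$ with $A,B>0$. In the basis \eqref{basis}, $\Theta''(0)$ is diagonal with entries $B,\frac12(A+B),\frac12(A-B)$. Since $\ell(b^2)<0$, we have $A<B$. This proves (H1). The numbers $T/s_j$ are $-B$ and $\frac12(B\pm A)$, which proves (H2).
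\end{proof}

We now introduce coordinates near the modulated waves. Choose the origin so that $p(0)\ne0$. Fix $\alpha\in C_c^\infty(-\frac T4,\frac T4)$ and $\tilde\alpha\in C_c^\infty(\frac T4,\frac{3T}4)$ with $\int\alpha p=\int\tilde\alpha=1$, and let $\alpha_n,\tilde\alpha_n$ be their translates by $nT$. To a function $z$ associate
\[
d_n=\int\alpha_nz,\qquad v=z-\|\alpha\|_{L^2}^{-2}\sum d_n\alpha_n,\qquad\kappa=\sum d_n\tilde\alpha_n.
\]
Thus $z$ encodes a pair $(v,\kappa)$ with $\int\alpha_nv=0$ for all $n$. We say that $z$ \emph{represents} $u$ if
\begin{equation}\label{rep}
u(y+\psi(y))=U(y)+v(y),\qquad\psi'=\kappa.
\end{equation}
On the support of $\alpha_n$ the phase $\psi$ equals a constant $\psi_n$, and $d_n=\psi_{n+1}-\psi_n$. From now on $\|\cdot\|$ is the $H^1(\RM)$ norm. Clearly $\|z\|\simeq\|v\|+\|\kappa\|$.

This normalization costs nothing. Suppose $u(y+\tilde\psi(y))=U+\tilde v$ with $\|\tilde\psi'\|+\|\tilde v\|=\delta$ small. The implicit function theorem solves $\int\alpha_n(u(\cdot+\psi_n)-U)=0$, with $|\psi_n-\tilde\psi(nT)|$ bounded by the local norm of $(\tilde\psi',\tilde v)$. Then $\|\psi-\tilde\psi\|\lesssim\delta$, and a bi-Lipschitz change of variable gives $\|z\|\lesssim\delta$. So $\|z\|$ is equivalent to the distance to $U$ up to phase modulation.

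Put $w=U+v$, $J=1+\kappa$ and $D=J^{-1}\partial_y$, so that $m=D^2w+W'(w)$ and $Z=\frac12(Dw)^2+W(w)$. Equation \eqref{eq} becomes
\[
v_t=\psi_tDw+Dm,\qquad\dot\psi_n=-\frac{\int\alpha_nm_y}{\int\alpha_nw_y},
\]
which we abbreviate as
\begin{equation}\label{z}
z_t=\cF(z)=\cA z+N(z),\qquad\cA=\cF'(0).
\end{equation}
The map $\cF$ is \emph{local}: it commutes with translation by $T$, and its value at $y$ depends only on $z$ in $[y-3T,y+3T]$. Direct differentiation gives the conservation laws
\begin{align}
&\partial_t\rho^k=\partial_yF^k,&&\rho^k=Jk(w)-k(U),\qquad F^k=\psi_tk(w)+k'(w)m-k''Z,\label{rho}\\
&\partial_te+\partial_yg=0,&&e=J\big((Dw)^2-2W(w)\big)-2p^2-2(pv)_y,\label{energy}\\
&&&g=m^2-2(Dw-p)v_t+2\psi_tZ.\nonumber
\end{align}
With time derivatives replaced by means of \eqref{z}, these are identities between local functions of $z$. Both $e$ and $g$ vanish to second order at $z=0$. Subscripts $1$, $2$ and $\ge2$ will denote linear, quadratic and nonlinear parts.

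All derivatives of $\kappa$ and $\psi_t$ are controlled by local norms of $z$. Hence, when tested against a smooth function, $\cF,\rho^k,F^k$ and $e$ are smooth functions of small $z\in H^1_{\rm loc}$. After one integration by parts, $g$ is a polynomial of degree two in $(v',v'')$ whose coefficients are smooth $L^\infty_{\rm loc}$-valued functions of $z\in H^1_{\rm loc}$.

The wave $Z=h(u)$ is represented by a $T$-periodic function $z(h)$, with
\begin{equation}\label{family}
\cF(z(h))=0,\qquad T\av{\rho^k}=\Theta'(h)[k]-\Theta'(0)[k],\qquad F^k=\Phi(k,h).
\end{equation}
We write $r(h)=z'(0)h$ and $r_j=r(h_j)$. These are the tangent vectors to the family of periodic waves.

We consider data $z(0)\in H^\infty$, but all constants will depend only on the $H^1$ norm. The corresponding $u_0$ lies in $C_b^\infty$, and $m(u_0)\in H^\infty$. The classical energy method gives a unique local solution $u=u_0+\tilde u$ with $\tilde u\in C_tH^\infty$, which persists while $\|\tilde u\|_{H^2}$ is bounded. As in \cite{K1}, a bound on $\|\tilde u\|$ suffices, because the derivative of $\int(\tilde u_{xx}^2-\frac53f'(u)\tilde u_x^2)$ is then $O(1+\|\tilde u\|_{H^2}^2)$. Finally $\|\psi_t\|\lesssim\|z\|$, so $\|\tilde u(t)\|\lesssim(1+t)\sup\|z\|$. The solution and its representation therefore persist as long as $\|z\|$ remains small.

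\section{Virial and Floquet Calculations}\label{s:floquet}

In this section time derivatives are given by the linear equation $z_t=\cA z$. Put
\[
V=v-\psi p,\qquad\mu=V''+qV,\qquad Y=pV'-p'V.
\]
The correspondence between $z$ and $V$ modulo $p$ is bijective, since $\psi_n=-\int\alpha_nV$. It turns $z_t=\cA z$ into the usual linearized equation $V_t=\mu'$. The quantities $\mu$ and $Y$ are the linear parts of $m$ and $Z$, and they are local functions of $z$. They satisfy
\[
Y'=p\mu,\qquad Y_t=p^2(\mu'/p)'.
\]
If $z\in H^2_{\rm loc}$ and $Y=0$, then $V$ is a multiple of $p$, so $z=0$. Expanding \eqref{energy} gives $e_2=(v'-\kappa p)^2-qv^2+2\kappa p'v$, and
\begin{align}
e_2&=V'^2-qV^2+(2\psi p'v-\psi^2pp')'=\frac{Y^2}{p^2}+\Big(\frac{p'}pv^2\Big)',\label{e2}\\
g_2&=\mu^2-\frac{2Y\mu'}p-\frac{2p'}pvv_t.\label{g2}
\end{align}
For $z=r(h)$ we have $Y=h(U)$, $g_2=\Phi(h,h)$ and $\av{e_2}=-\ell(h^2)/T$.

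\begin{lemma}[Virial identity]\label{l:virial}
Let $j\in\{1,2\}$ and $H_j=h_j(U)$. There is a smooth periodic function $\gamma_j>0$, with $\av{\gamma_jp^2}=1/s_j$, such that for all smooth $z$
\begin{equation}\label{virial}
\gamma_jp^2g_2+2\gamma_jpp'vv_t-e_2=3\gamma_j\Big(Y'-\frac{H_j'}{H_j}Y\Big)^2+\partial_y\mathfrak q_j,
\end{equation}
where $\mathfrak q_j$ is a local quadratic form in $z$ with smooth periodic coefficients. Moreover $s_1>s_2$.
\end{lemma}

\begin{proof}
We drop the index $j$. For any $\gamma$, the relation $Y'=p\mu$ gives
\[
\gamma p^2\Big(\mu^2-\frac{2Y\mu'}p\Big)-\frac{Y^2}{p^2}=3\gamma Y'^2-\varOmega Y^2+\Big(\frac{(\gamma p)'}pY^2-2\gamma pY\mu\Big)',\qquad\varOmega=\Big(\frac{(\gamma p)'}p\Big)'+\frac1{p^2}.
\]
Suppose that $\gamma$ is smooth and solves $\varOmega H=-3(\gamma H')'$. Completing the square and using \eqref{e2} and \eqref{g2}, we obtain \eqref{virial} with
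\[
\mathfrak q=\frac{(\gamma p)'Y^2-p'v^2}p-2\gamma pY\mu+3\gamma\frac{H'}HY^2.
\]
Since $\varOmega$ is then smooth, $\gamma p'^2=1$ at the turning points. There $Y=-p'v$, so the coefficients of $\mathfrak q$ are smooth.

To find $\gamma$, put $G=H\gamma p$ and use $\partial_u=p^{-1}\partial_y$. The equation becomes
\begin{equation}\label{G}
-(h\partial_u)^2G+\Phi(h,h)G=h^3/p^3.
\end{equation}
By \eqref{basis}, the homogeneous solutions are $k/h$ with $k\in h^\perp$. For a suitable basis $k_1,k_2$ of $h^\perp$, variation of constants gives
\[
G=(k_1I_2-k_2I_1)/h,\qquad\partial_yI_i=hk_i/p^2.
\]
The integrand is even about each turning point. Take the primitive $I_i$ that is odd about one of them. Since $\ell(hk_i)=0$, it is periodic and odd about all of them, with at most simple poles. The poles cancel in $G$. So $G$ is smooth and odd about each turning point, and $\gamma=G/(Hp)$ is smooth and even.

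On a half period where $p>0$, the right side of \eqref{G} is positive and $G$ vanishes at both ends. By Lemma \ref{l:h}, $h_{3-j}/h_j$ is a positive homogeneous solution, so the maximum principle gives $G>0$ inside. Hence $\gamma>0$.

Averaging \eqref{virial} for $z=r_j$ gives $\av{\gamma_jp^2}=1/s_j$. Averaging it for $j=1$ and $z=r_2$ gives $1/s_2-1/s_1>0$.
\end{proof}

\begin{lemma}\label{l:mourre}
There are a smooth function $\sigma$, with $\sigma'>0$ periodic and $1/s_1<\av{\sigma'}<1/s_2$, and a smooth periodic function $b$, with the following property. After $(e,g)$ is replaced by $(e-(bv^2)_y,\ g+2bvv_t)$,
\begin{equation}\label{mourre}
\int(\sigma'g_2-e_2)\,dy\ge c\|z\|_{H^2}^2\qquad\text{for all }z\in H^\infty.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma=\frac12(\gamma_1+\gamma_2)$, $\sigma'=\gamma p^2+\eta$ and $b=\gamma pp'/\sigma'$, with $\eta>0$ small. Since $H_1$ and $H_2$ are independent, the sum of the two squares in \eqref{virial} controls $Y$ in $L^2$ on each period. The integral of the original $g_2$ has principal part $3\int v''^2$. So the left side of \eqref{mourre} is at least
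\[
c\|Y\|_{L^2}^2+\eta\big(c\|z\|_{H^2}^2-C\|z\|^2\big).
\]
Apply Ehrling's lemma on each interval $[(n-1)T,(n+2)T]$ to $V$, normalized by $\int\alpha_nV=0$. Since $Y=0$ then implies $V=0$, summing over $n$ gives $\|z\|^2\le\vartheta\|z\|_{H^2}^2+C_\vartheta\|Y\|_{L^2}^2$ for every $\vartheta>0$. Choose first $\vartheta$ and then $\eta$ small.
\end{proof}

In Sections \ref{s:stab} and \ref{s:slow}, $(e,g)$ denotes the modified pair. It still satisfies \eqref{energy}, and the conserved quadratic energy $\cE(z)=\int e_2$ is unchanged.

Let $\cA_\xi$ be the action of $\cA$ on functions with $z(y+T)=e^{i\xi T}z(y)$. This is an analytic family with compact resolvent, and it conserves the Hermitian form $\cE_\xi=\av{e_2}$. We write its eigenvalues as $-i\omega$. We use analytic perturbation theory \cite{K2} freely.

\begin{proposition}\label{p:floquet}
All the frequencies $\omega$ are real, and the following hold.
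\begin{itemize}
\item[(i)] There is a real projection $\Pi$, commuting with $\cA$ and with translation by $T$, whose kernel $\Pi(y,y')$ is smooth and decays exponentially in $y-y'$ together with its derivatives. It is $\cE$-orthogonal, and
\[
\|z\|_*^2:=\cE((1-\Pi)z)-\cE(\Pi z)\simeq\|z\|^2.
\]
\item[(ii)] The frequency $\omega=0$ occurs only at $\xi=0$. It is semisimple, with eigenspace $r(\cP)$. Three analytic branches pass through it, with eigenvectors $r_j$ at $\xi=0$ and
\[
\omega_j(\xi)=s_j\xi+\beta_j\xi^3+O(\xi^5),\qquad\beta_j\ne0.
\]
Branch $1$ has positive energy, and branches $2,3$ have negative energy.
\item[(iii)] At a point where $\omega\ne0$, an analytic branch satisfies $\omega'(\xi)>s_1$ if its energy is positive, and $s_3<\omega'(\xi)<s_2$ if its energy is negative.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the origin.} For $\xi\ne0$ modulo $2\pi/T$, \eqref{e2} identifies $\cE_\xi$ with the form of the Hill operator $-\partial^2-q$. Its null function $p$ has two zeros per period, so $0$ is an edge of the second gap. Hence $\cE_\xi$ is nondegenerate with exactly two negative directions, and $\omega\ne0$.

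If $\cA_0z=0$, then $\mu'$ is a multiple of $p$. So $Y=h(U)$ for some $h\in\cP$, and $z=r(h)$. By \eqref{rho} and \eqref{family}, the functionals $\av{\rho_1^k}$ vanish on the range of $\cA_0$ and equal $\ell(kh)/T$ on $r(h)$. By (H1) the eigenvalue $0$ is semisimple. On its perturbed spectral subspace we have
\[
\av{e^{-i\xi y}\rho_1^k(\cA z)}=i\xi\av{e^{-i\xi y}F_1^k(z)}.
\]
Thus $\cA_\xi/(-i\xi)$ is an analytic $3\times3$ matrix whose eigenvalues at $\xi=0$ are the $s_j$. This gives three analytic branches. Their energies have the signs of $-\ell(h_j^2)$, so they are real, and they are odd by conjugation.

The form $\cE_0$ is also nondegenerate. Indeed, by \eqref{e2} a null vector has $\mu=0$, so it lies in $r(\cP)$, where (H1) applies. By continuity $\cE_0$ has two negative directions.

\emph{Step 2: spectral stability.} For real $\omega\ne0$ consider the equation $\mu'=-i\omega V$, with monodromy $\MM(\omega)$ in the coordinates $(V',\mu,\mu')$. It preserves the flux
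\[
\Phi=|\mu|^2-2\operatorname{Re}(\overline{V'}\mu'),
\]
a Hermitian form of signature $(2,1)$. The polarized energy identity gives
\[
\Phi(\MM^{-1}\MM_\omega V,\tilde V)=iT\cE_\xi(V,\tilde V)
\]
for solutions with the same multiplier $e^{i\xi T}$, $\xi$ real. It also gives $\cE_\xi\,d\omega=\Phi\,d\xi$ along any smooth curve of Bloch solutions. For such solutions $g_2=\Phi$ and $\operatorname{Re}(\bar vv_t)=0$, so \eqref{virial} yields
\begin{equation}\label{gap}
\frac{\Phi}{s_j}-\cE_\xi=3\Big\langle\gamma_j\Big|Y'-\frac{H_j'}{H_j}Y\Big|^2\Big\rangle>0,\qquad j=1,2.
\end{equation}
The inequality is strict because a multiple of $H_j$ has $Y_t=0$.

For small $\omega>0$ the multipliers are $e^{iT\xi_j(\omega)}$, where $\xi_j$ is the inverse of $\omega_j$. The signs of $\Phi$ on the eigenvectors are $+,-,+$. Let $(0,\omega_0)$ be the maximal interval on which the second multiplier is simple. There it stays on the unit circle with $\Phi<0$. Since $\Phi$ is positive on the orthogonal complement, $\xi_1$ and $\xi_3$ also continue as real analytic functions. By \eqref{gap},
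\[
\xi_1',\ \xi_3'<1/s_1<1/s_2<\xi_2'.
\]
Hence $\omega_0<\infty$, and $\xi_2(\omega_0)=\xi_k(\omega_0)+2\pi/T$ for some $k\in\{1,3\}$.

Follow $\xi_2$ as $\omega$ goes from $0$ to $\omega_0$, and then $\xi_k+2\pi/T$ as $\omega$ returns to $0$. This path runs from $0$ to $2\pi/T$. It crosses all but countably many $\xi$ in the forward direction with nonzero speed, and at such a crossing $\cE_\xi=\Phi\,d\xi/d\omega<0$. Together with conjugation, this gives two eigenvectors of negative energy, with frequencies of opposite signs, for a dense set of $\xi$. The energy is positive on their orthogonal complement. An eigenvector with nonreal frequency would lie in that complement and have zero energy, which is impossible. By continuity all frequencies are real for every $\xi$.

\emph{Step 3: the projection.} No $\xi_j'$ vanishes on $(0,\omega_0)$, since otherwise nearby real values of $\xi$ would be attained at nonreal $\omega$. So $\xi_3<0<\xi_1<\xi_2$ and $k=3$. The three multipliers are distinct on $(0,\omega_0)$, and $e^{iT\xi_1}$ is still simple at $\omega_0$.

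Thus every $\xi\in(0,2\pi/T)$ carries an eigenvector of negative energy with frequency in $(0,\omega_0]$. At the junction $\omega=\omega_0$, take a limit of eigenvectors from branch $2$. It has $\Phi\le0$, and so $\cE_\xi<0$ by \eqref{gap}. An eigenvector of nonzero energy has no Jordan chain. The eigenvalue is therefore simple, provided the eigenspace at the junction is one-dimensional.

Suppose it is two-dimensional. Then $\Phi$ has signature $(1,1)$ on it, and $\Phi/s_1-\cE_\xi$ is positive definite. So the two forms can be diagonalized together, with distinct values of $\cE_\xi/\Phi$. By first order perturbation theory, $\xi_2$ and $\xi_3$ extend analytically through $\omega_0$ with these values as slopes. As before $\xi_3'(\omega_0)\ne0$, so $\xi_3'(\omega_0)<0$. Then $\cE_\xi$ is negative definite on the eigenspace. With the eigenvector of negative frequency we get three negative directions, a contradiction.

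Let $\Pi_\xi$ be the spectral projection on the two eigenvectors of negative energy. Near $\xi=0$ it is the projection on branches $2$ and $3$. Hence it is analytic and periodic in $\xi$, with a smooth kernel. The form $\cE_\xi$ is negative on its range and coercive on its null space, uniformly in $\xi$. The Bloch transform gives (i).

\emph{Step 4: group velocities.} The bounds $\omega'>s_1$ and $\omega'<s_2$ in (iii) follow from \eqref{gap} and $\omega'=\Phi/\cE_\xi$. On branch $j\in\{1,2\}$ write $Y=H_j+\omega Y_1+\cdots$. The equation $-i\omega Y=p^2(\mu'/p)'$ shows that $Y_1$ is not a multiple of $H_j$. So the right side of \eqref{gap} has exact order $\omega^2$, and $\beta_j\ne0$.

For $\operatorname{Im}\omega>0$ no multiplier lies on the unit circle. Near the origin only $e^{iT\xi_3}$ lies outside it. Therefore $-\xi_3$ extends to an analytic map of the upper half plane into itself, which is real and odd on $(-\omega_0,\omega_0)$. Its Herglotz representation gives
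\[
-\xi_3'(\omega)=b_0+\int\frac{d\lambda(t)}{(t-\omega)^2},
\]
with a nonnegative even measure $\lambda$ carried by $|t|\ge\omega_0$. We have $\lambda\ne0$, because the simple eigenvalue has a maximum at the junction, which makes $\xi_3'$ unbounded. So $-\xi_3'$ is even, with positive second derivative. This gives $\beta_3\ne0$ and $\omega'>s_3$ on branch $3$. On branch $2$ and at the junction, $\omega'\ge0$.
\end{proof}

\section{Nonlinear Stability}\label{s:stab}

We can now prove the first main result.

\begin{thm}\label{t:stab}
Assume {\rm(H1)} and {\rm(H2)}. There are $\delta_0,c,C>0$ such that, if $z(0)\in H^\infty$ and $\|z(0)\|\le\delta\le\delta_0$, then the solution of \eqref{eq} exists on $[0,c\delta^{-2}]$ and satisfies there
\[
\|u(\cdot+\psi(\cdot,t),t)-U\|_{H^1}+\|\psi_y(t)\|_{H^1}\simeq\|z(t)\|\le C\delta.
\]
\end{thm}

\begin{proof}
\emph{Step 1: two density--flux identities.} Put $z_-=\Pi z$ and $z_+=z-z_-$. For a local function $\varphi$ write $\varphi(z|z_-)=\varphi(z)-\varphi(z_-)-\varphi'(z_-)z_+$. Define
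\[
e_-=-e(z_-),\qquad g_-=-g(z_-),\qquad e_+=e(z|z_-),\qquad g_+=g(z|z_-).
\]
The function $z_-$ solves \eqref{z} with the smooth residual $R=\Pi N(z)-N(z_-)$. The identity $e'(z)\cF(z)+\partial_yg(z)=0$, and its derivative at $z_-$ in the direction $z_+$, give
\begin{equation}\label{df}
\begin{aligned}
\partial_te_-+\partial_yg_-&=-e'(z_-)R,\\
\partial_te_++\partial_yg_+&=-e''(z_-)[R,z_+]-e'(z_-)N(z|z_-).
\end{aligned}
\end{equation}
There is no loss of derivatives on the right, since $R$ and $z_-$ are smooth.

\emph{Step 2: local positivity.} For small $\nu>0$ and $\zeta\in\RM$ set
\[
\theta_\zeta(y)=\operatorname{sech}\big(\nu(\sigma(y)-\zeta)\big),\qquad a_\pm(\zeta)^2=\int\theta_\zeta(z_\pm^2+z_\pm'^2)\,dy,\qquad a=a_++a_-.
\]
These envelopes satisfy $a_\pm(\zeta)\le e^{\nu|\zeta-\zeta'|}a_\pm(\zeta')$. Near $\sigma^{-1}(\zeta)$ they dominate the local $H^1$ norm of $z_+$ and all local Sobolev norms of $z_-$. Since $\nu$ is small, $\Pi$ preserves local bounds by products of at most four envelopes. Let
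\[
\varrho_\pm(\zeta)=\int\theta_\zeta e_\pm\,dy,\qquad\cG_\pm(\zeta)=\int\theta_\zeta\sigma'g_\pm\,dy.
\]
We claim that, for fixed small $\nu$ and then small $\|z\|$,
\begin{equation}\label{pos}
\varrho_\pm\simeq a_\pm^2,\qquad\pm(\cG_\pm-\varrho_\pm)\ge c\,a_\pm^2.
\end{equation}
Indeed, every derivative of $\theta_\zeta^{1/2}$ is $O(\nu\theta_\zeta^{1/2})$. So this weight commutes with $\Pi$ and with local quadratic forms, up to relative errors $O(\nu)$. For the quadratic parts, \eqref{pos} follows by applying Proposition \ref{p:floquet}(i) and \eqref{mourre} to $\theta_\zeta^{1/2}z_\pm$. The second inequality is obtained with the weighted $H^2$ norm on the right. By the structure of $e$ and $g$ noted in Section \ref{s:waves}, the higher order parts are $O(\|z\|)$ times the same weighted norms squared, and they are absorbed.

\emph{Step 3: the sources.} Let $B=e''(0)$. We have
\[
R=\Pi N(z_+)-(1-\Pi)N(z_-)+\Pi\big(N(z)-N(z_+)-N(z_-)\big),
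\]
and the last term is locally $O(a_+a_-)$. The right sides of \eqref{df} are therefore sums of three kinds of terms:
\begin{itemize}
\item[(a)] $B(z_-,(1-\Pi)N(z_-))$ in the first equation, and $-B(\Pi N(z_+),z_+)$ in the second;
\item[(b)] multiples of $B(z_1,N_2(z_2,z_3))$ and $B(z_1,\Pi N_2(z_2,z_3))$, where each $z_i$ is $z_+$ or $z_-$ and both signs occur;
\item[(c)] terms that are locally $O(a^4)$.
\end{itemize}
The terms (a) are small corrections to the flux. To see this, let $K_\zeta(y)=\int_\zeta^\infty\theta_{\zeta'}(y)\,d\zeta'$. If $\Pi z_1=0$ and $\Pi z_2=z_2$, then
\[
\int\theta_\zeta B(z_1,z_2)\,dy=-\partial_\zeta\int K_\zeta B(z_1,z_2)\,dy.
\]
Up to commutators with local operators, the last integral is $\int B(z_1,K_\zeta z_2)$. By orthogonality this equals $\int B(z_1,[K_\zeta,\Pi]z_2)$. The derivatives of $K_\zeta$ are $O(\theta_\zeta)$, so all these commutators are bounded by the product of the envelopes of $z_1$ and $z_2$ at $\zeta$. Thus the terms (a) change $\cG_\pm$ by $O(\|z\|a_\pm^2)$, which preserves \eqref{pos}. We include them in $\cG_\pm$ and obtain
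\begin{equation}\label{law}
\partial_t\varrho_\pm+\partial_\zeta\cG_\pm=S_\pm,\qquad\|S_\pm\|_{L^1}\lesssim\int(a\,a_+a_-+a^4)\,d\zeta,
\end{equation}
where $S_\pm$ is the integral of the terms (b) and (c) against $\theta_\zeta$.

\emph{Step 4: the interaction functional.} Define
\[
\cM=\int(\varrho_++\varrho_-)\,d\zeta,\qquad\cD=\int a_+^2a_-^2\,d\zeta,\qquad Q=\iint_{\zeta<\zeta'}\varrho_+(\zeta)\varrho_-(\zeta')\,d\zeta\,d\zeta'.
\]
Then $\cM=c_\nu\|z\|_*^2+O(\|z\|^3)$ for a constant $c_\nu>0$, and $0\le Q\le\cM^2$. By \eqref{law},
\[
\|S_\pm\|_{L^1}\lesssim\cM^{1/2}\cD^{1/2}+\cM^2.
\]
By \eqref{pos},
\[
\cG_+\varrho_--\cG_-\varrho_+=(\cG_+-\varrho_+)\varrho_-+(\varrho_--\cG_-)\varrho_+\ge c\,a_+^2a_-^2.
\]
Hence, with $W_+=\int_\zeta^\infty\varrho_-$ and $W_-=\int_{-\infty}^\zeta\varrho_+$,
\begin{equation}\label{Q}
Q'\le-c\cD+\int(S_+W_++S_-W_-)\,d\zeta\le-\tfrac c2\cD+C\cM^3.
\end{equation}
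On any interval of length $t$ where $\cM\le C_1\delta^2$ and $t\delta^2\le C_1$, it follows that
\begin{equation}\label{bil}
\int\cD\,dt\lesssim\delta^4,\qquad\int\|S_\pm\|_{L^1}\,dt\lesssim\delta^2(t\delta^2)^{1/2},
\end{equation}
with constants depending on $C_1$. Since $\cM'=\int(S_++S_-)\,d\zeta$, a continuity argument bounds $\cM$ by $C\delta^2$ as long as $t\delta^2\le c$. The continuation criterion of Section \ref{s:waves} completes the proof.
\end{proof}

\section{The Slow Modulation Limit}\label{s:slow}

From now on $\delta=\eps^{3/2}$, so that $\delta^{-2}=\eps^{-3}$. In the frame of the $j$th characteristic we use the variables
\[
X=\eps(y-s_jt),\qquad\tau=\eps^3t.
\]
On this time scale $\psi(t)-\psi(0)$ is bounded in $L^\infty$, by interpolation between $\|\psi_t\|\lesssim\delta$ and $\|\psi_y\|\lesssim\delta$. Also $\psi(y,0)-\psi(0,0)$ is bounded for $|y|\lesssim\eps^{-3}$. So it makes no difference whether $X$ is formed with $y$ or with $x$.

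The amplitude of the $j$th modulation is defined from the conserved density \eqref{rho} by
\[
A_j^\eps(X,\tau)=\frac T{\ell(h_j^2)}\,\eps^{-2}\rho^{h_j}(z)(y,t).
\]
It is bounded in $L^2(dX)$ when $\|z\|\lesssim\delta$.

We use the following facts about \eqref{kdv}. For data in $L^2(\RM)$ there is a global solution in $C(\RM;L^2)$, and it conserves the $L^2$ norm \cite{Bo}. It lies in $C(\RM;H^1)$ if the data are in $H^1$ \cite{KPV}. It is the only distributional solution in $L^\infty(0,\tau_0;L^2)$ with these data \cite{Z}.

\begin{thm}\label{t:kdv}
Assume {\rm(H1)} and {\rm(H2)}. Let $z=z^\eps$ be smooth solutions of \eqref{z} with $\|z(t)\|\le C_0\delta$ for $0\le t\le\tau_0\eps^{-3}$. Fix $j$, and suppose that $A_j^\eps(\cdot,0)\rightharpoonup A_j^0$ weakly in $L^2$. Let $A_j$ solve \eqref{kdv} with data $A_j^0$. Then $A_j^\eps(\cdot,\tau)\rightharpoonup A_j(\cdot,\tau)$ uniformly in $\tau\in[0,\tau_0]$, and for every $R$
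\begin{equation}\label{local}
\int_0^{\tau_0}\!\!\int_{|X|\le R}\big|\eps^{-2}z-A_j\,r_j(y)\big|^2+\big|\eps^{-2}z_y-A_j\,r_j'(y)\big|^2\,dX\,d\tau\to0.
\end{equation}
\end{thm}

By Theorem \ref{t:stab}, the bound on $z$ holds with $\tau_0=c$ for \emph{all} smooth data with $\|z(0)\|\le\delta$. The weak convergence of the data always holds along a subsequence.

\begin{proof}
\emph{Step 1: the amplitude equation.} Let $\rho,F$ be $\rho^{h_j},F^{h_j}$ multiplied by $T/\ell(h_j^2)$. For $|\xi|\le\xi_0$ small, let $\Lambda_\xi$ be the analytic left Bloch eigenvector of branch $j$, so that $\Lambda_\xi(\cA z)=-i\omega_j\Lambda_\xi(z)$. By Step 1 of Proposition \ref{p:floquet} we can normalize it so that
\[
\Lambda_\xi(z)=\int e^{-i\xi y}\big(\rho_1(z)+i\xi\,l(\xi,y)z\big)\,dy,
\]
with $l$ smooth and periodic in $y$. Define $\hat b(\xi,t)$ by the same formula, with $\rho$ in place of $\rho_1$. Then $|\hat b-\Lambda_\xi(z)|\lesssim\delta^2$, and \eqref{rho} gives
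\begin{equation}\label{b}
\partial_t\hat b+i\omega_j\hat b=i\xi\,n,\qquad n=\int e^{-i\xi y}\Big(\frac{\omega_j}\xi\rho_{\ge2}+F_{\ge2}+lN(z)\Big)dy=O(\delta^2).
\end{equation}
Put $\xi=\eps\Xi$ and $\hat B^\eps(\Xi,\tau)=\eps^{-1}e^{is_j\xi t}\hat b$. On bounded sets of $\Xi$, this function is within $o(1)$ in $L^2$ of the Fourier transform of $A_j^\eps$. By \eqref{b} it is uniformly Lipschitz in $\tau$ with values in $L^2$. Along a subsequence, therefore, $A_j^\eps\rightharpoonup A$ uniformly in $\tau$, for some weakly continuous $A\in L^\infty L^2$ with $A(0)=A_j^0$.

\emph{Step 2: all other modes leave the characteristic.} Write
\[
[\varphi]^2=\eps^3\int_0^{\tau_0\eps^{-3}}\!\!\int_{|y-s_jt|\le R/\eps}|\varphi|^2\,dy\,dt.
\]
Consider a wave packet $\varphi=\int_{\mathcal I}e^{i\xi y}r(\xi,y)\hat\varphi(\xi,t)\,d\xi$, with $r$ smooth and periodic in $y$. Suppose that $|\omega'-s_j|\ge d$ on the interval $\mathcal I$, and that
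\[
\|\hat\varphi\|_{L^2}\lesssim\delta,\qquad\|\partial_t\hat\varphi+i\omega\hat\varphi\|_{L^2}\lesssim\varkappa\delta^2.
\]
For a free solution, expand $r$ in a Fourier series in $y$, and apply Plancherel's theorem in $t$ at fixed $y-s_jt$. This bounds the squared $L^2$ norm over the strip $|y-s_jt|\le R/\eps$ by $CR(d\eps)^{-1}\|\hat\varphi(0)\|_{L^2}^2$. Now use Duhamel's formula on consecutive time intervals of length $(\varkappa\delta)^{-1}$. Provided this length is at most $\tau_0\eps^{-3}$, we get
\begin{equation}\label{packet}
[\varphi]^2\lesssim R\,\delta^2\,\eps^{1/2}\varkappa/d.
\end{equation}

The operator $\cA$ is skew-adjoint for $\|\cdot\|_*$, and we split $z$ spectrally into four parts.

The part with $|\omega|>\Omega$ has the form $\cA\tilde z$ with $\|\tilde z\|\lesssim\delta/\Omega$. It is $O(\delta/\Omega)$ in $H^{-2}$, hence $O(\delta\Omega^{-1/3})$ in $L^2$.

Next take the part with $|\omega|\le\Omega$, leaving out the arc $|\xi|\le\xi_0$ of branch $j$. By Rellich's theorem it is a finite sum of packets carried by analytic arcs. For each of them $\varkappa\simeq1$, and $d\simeq1$ by Proposition \ref{p:floquet}(ii) and (iii). So \eqref{packet} shows that this part has $[\,\cdot\,]=o(\delta)$.

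On the remaining arc we may use $\hat b$ as the amplitude, with an error $O(\delta^2)$. On a dyadic piece $|\xi|\simeq\lambda\ge K\eps$, with $K$ large, we have $d\simeq\lambda^2$ because $\beta_j\ne0$, and $\varkappa=\lambda^{3/2}$ by \eqref{b}. Hence $[\varphi]\lesssim R^{1/2}\delta(\eps/\lambda)^{1/4}$. These pieces sum to $O(R^{1/2}\delta K^{-1/4})$.

Finally, the part $|\xi|\le K\eps$ equals $\eps^2r_j(y)$ times the restriction of $B^\eps$ to the frequencies $|\Xi|\le K$, up to $o(\delta)$ in $L^2$. Weak convergence of band-limited functions is locally uniform.

Letting $\eps\to0$ and then $K,\Omega\to\infty$, we obtain $[z-\eps^2Ar_j]=o(\delta)$.

To treat $z_y$, take a smooth cutoff $\chi(X)$ and integrate \eqref{energy} against a bounded primitive of $\chi^2$. Since $\int\chi^2(g-s_je)\,dy\ge c\|\chi z_{yy}\|_{L^2}^2-C\delta^2$, we get $[z_{yy}]\lesssim\delta$. Approximating $A$ by band-limited functions and interpolating proves \eqref{local} with $A$ in place of $A_j$.

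\emph{Step 3: the limit equation.} Test \eqref{b} with a function $\phi(X,\tau)$ that is smooth and has compact support in $(\Xi,\tau)$. The linear terms tend to those of \eqref{kdv}. Up to $o(1)$, the nonlinear term is the integral of $\phi_X$ against
\[
\eps^{-3}\big(s_j\rho_{\ge2}+F_{\ge2}+l(0,\cdot)N(z)\big)\,dy\,d\tau.
\]
The quadratic part of this expression is continuous in the norm of \eqref{local}. Its higher order part contributes $O(\delta)$, and the region $|X|>R$ contributes little because $\phi$ decays. So $A$ satisfies $A_\tau-\beta_jA_{XXX}=\gamma_*(A^2)_X$, where $\gamma_*$ is the mean of the quadratic part evaluated at $r_j$.

To compute $\gamma_*$, note that the eigenvalue equation for $\Lambda_\xi$, at first order in $\xi$, gives $\av{s_j\rho_1+F_1+l(0,\cdot)\cA z}=0$ for periodic $z$. Take $z=z(\lambda h_j)$, for which $\cA z+N(z)=0$. By \eqref{family} and \eqref{char},
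\[
\av{s_j\rho_{\ge2}+F_{\ge2}+l(0,\cdot)N}=\av{s_j\rho+F}=-\tfrac12\Gamma_j\lambda^2+O(\lambda^3).
\]
Thus $\gamma_*=-\Gamma_j/2$, and $A$ solves \eqref{kdv}. By uniqueness $A=A_j$, and the whole family converges.
\end{proof}

For general data, part of the energy is carried away from the characteristics by other modes. If this part is negligible at the start, it remains so, and the restriction on $\tau_0$ disappears.

\begin{thm}\label{t:long}
Assume {\rm(H1)} and {\rm(H2)}. Let $A_1,A_2,A_3$ solve \eqref{kdv} with data in $H^1(\RM)$, and put
\[
z^a(y,t)=\eps^2\sum_{j=1}^3A_j\big(\eps(y-s_jt),\eps^3t\big)\,r_j(y).
\]
Suppose that $z(0)\in H^\infty$ and $\|z(0)-z^a(0)\|=o(\eps^{3/2})$. Then for every $\tau_0>0$ the solution exists on $[0,\tau_0\eps^{-3}]$ when $\eps$ is small, and
\[
\sup_{0\le t\le\tau_0\eps^{-3}}\|z(t)-z^a(t)\|=o(\eps^{3/2}).
\]
\end{thm}

Since $\|z^a\|\simeq\eps^{3/2}$ unless all $A_j$ vanish, the relative error tends to zero.

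\begin{proof}
\emph{Step 1: reduction to the energy.} Theorem \ref{t:kdv} applies on any interval starting at $0$ on which $\|z\|\lesssim\delta$. Up to an error $\delta(o(1)+o_K(1))$ in $H^1$, the $j$th term of $z^a$ lies in the arc $|\xi|\le K\eps$ of branch $j$. These arcs are orthogonal for $\|\cdot\|_*$. The weak convergence of $A_j^\eps$ therefore gives $\|z-z^a\|_*^2=\|z\|_*^2-\|z^a\|_*^2+o(\delta^2)$. Since \eqref{kdv} conserves the $L^2$ norm, $\|z^a\|_*^2$ is constant up to $o(\delta^2)$. Hence, uniformly in $t$,
\begin{equation}\label{pyth}
c_\nu\|z-z^a\|_*^2=\cM(t)-\cM(0)+o(\delta^2).
\end{equation}

Fix $\tau_1>0$ and a small $c_1>0$, and let $\mathcal J$ be the time interval $\tau_1\le\tau\le\tau_1+c_1$. Suppose that $\|z\|\lesssim\delta$ up to the end of $\mathcal J$. Define
\[
\mathsf R=\limsup_{\eps\to0}\delta^{-2}\sup_{\mathcal J}\|z-z^a\|^2,\qquad\mathsf D=\limsup_{\eps\to0}\delta^{-4}\int_{\mathcal J}\cD\,dt.
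\]
Both are finite, by \eqref{bil}. Let $\mathsf R_1$ be defined like $\mathsf R$, at the single time $\tau=\tau_1$.

\emph{Step 2: a refined bound on the sources.} Call the set $|\zeta-\av{\sigma'}s_jt|\le R/\eps$ the $j$th window. The three windows are disjoint for $t\in\mathcal J$ and small $\eps$. Let $\varpi(\zeta,t)$ be a uniformly bounded weight which, on each window, converges uniformly to a continuous function of $(X,\tau)$. We claim that, uniformly over subintervals of $\mathcal J$,
\begin{equation}\label{refined}
\limsup_{\eps\to0}\delta^{-2}\Big|\iint\varpi S_\pm\,d\zeta\,dt\Big|\lesssim(c_1\mathsf R\mathsf D)^{1/2}+c_1\mathsf R.
\end{equation}

The envelope of $z^a$ is $O(\eps^2)=o(\delta)$ in $L^\infty$. So $\|a\|_{L^\infty}^2\lesssim(\mathsf R+o(1))\delta^2$, and the terms (c) contribute $c_1\mathsf R$. Outside the windows, the $L^2$ norm of $a$ is at most $C\delta(\mathsf R^{1/2}+o_R(1)+o(1))$. By the Cauchy--Schwarz inequality, the terms (b) contribute $(c_1\mathsf R\mathsf D)^{1/2}+o_R(1)$ there. It remains to show that the terms (b) contribute $o(\delta^2)$ in each window, which we cut off smoothly in $X$.

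Consider $j=2$ or $3$. For $j=1$ exchange the roles of $z_+$ and $z_-$. The window moves with speed $\av{\sigma'}s_j<1$ in the variable $\zeta$. Integrate the equation \eqref{law} for $\varrho_+$ against a bounded increasing function of $\eps(\zeta-\av{\sigma'}s_jt)$. By \eqref{pos} and \eqref{bil},
\begin{equation}\label{smooth}
\iint_{\rm window}a_+^2\,d\zeta\,dt\lesssim_R\delta^2/\eps.
\end{equation}
Thus the terms with two factors $z_+$ are $O(\delta^3/\eps)=o(\delta^2)$.

In the terms with one factor $z_+$, we replace the two factors $z_-$ by $\eps^2A_jr_j$. By \eqref{local}, the envelope of the difference is $o(1)$ in $L^2(d\zeta\,dt)$ on the window. It is multiplied either by $a_+a_-$ or by $O(\eps^2)a_+$. Both are $O(\delta^2)$ in $L^2$, by \eqref{bil} and \eqref{smooth}. So the error is $o(\delta^2)$. Up to $o(\delta^2)$, what remains is
\begin{equation}\label{rest}
\delta^2\iint\phi(X,\tau)\,\mathsf g(y)\,\eps^{-3}z_+\,dX\,d\tau.
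\end{equation}
Here $\phi$ is bounded with compact support, and $\eps^{-3}z_+$ is bounded in $L^2_{\rm loc}(dX\,d\tau)$ by \eqref{smooth}. The smooth periodic function $\mathsf g$ represents the mean of the trilinear term, with two of its arguments equal to $r_j$.

We show that $\mathsf g$ annihilates $\ker\cA_0$. Differentiating $\cF(z(h))=0$ twice shows that $N_2$ maps $\ker\cA_0\times\ker\cA_0$ into the range of $\cA_0$. This range is preserved by $\Pi_0$ and is $\cE_0$-orthogonal to $\ker\cA_0$. So every term (b) has mean zero when its three arguments lie in $\ker\cA_0$.

Hence $\mathsf g=\cA_0^t\tilde{\mathsf g}$ for a smooth periodic $\tilde{\mathsf g}$, where $\cA_0^t$ is the transpose. For $\phi\in C_c^\infty$, move $\cA$ onto $z_+$ in \eqref{rest} and use
\[
\cA z_+=\partial_tz_+-(1-\Pi)N(z).
\]
The derivatives of $\phi$ in $y$ and $t$ are $O(\eps)$. The term $N(z)$ contributes $O(\eps^{-3}\cdot\eps\delta^2)=O(\eps)$ to the integral. So \eqref{rest} is $O(\eps\delta^2)$. By density in $L^2$ it is $o(\delta^2)$ for general $\phi$. This holds uniformly over subintervals, since the functions $\phi$ that occur form a compact set in $L^2$. This proves \eqref{refined}.

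\emph{Step 3: conclusion.} By \eqref{pyth}, and \eqref{refined} with $\varpi=1$,
\[
\mathsf R\lesssim\mathsf R_1+(c_1\mathsf R\mathsf D)^{1/2}+c_1\mathsf R.
\]
The same bound holds for $\mathsf D$, by the first inequality in \eqref{Q}. Indeed, at $\tau=\tau_1$ the part of $z^a$ with positive energy lies far to the right of the parts with negative energy, so $Q\lesssim\delta^4(\mathsf R_1+o(1))$ at that time. Moreover $\delta^{-2}W_\pm=\varpi_\pm+O(\mathsf R^{1/2})+o(1)$, where the weights $\varpi_\pm$ are computed from $z^a$ and are admissible in \eqref{refined}. The error $O(\mathsf R^{1/2})$ contributes $\mathsf R^{1/2}\big((c_1\mathsf D)^{1/2}+c_1\mathsf R\big)$, by \eqref{law}, and $\mathsf R$ is bounded.

Adding the two bounds gives $\mathsf R\lesssim\mathsf R_1$ when $c_1$ is small. If $\mathsf R_1\le1$, Theorem \ref{t:stab} provides the assumed bound on $z$ over $\mathcal J$. All constants, including $c_1$, then depend only on the wave and on the conserved norms $\|A_j\|_{L^2}$.

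For small $\tau_1$, \eqref{bil} and \eqref{pyth} give $\|z-z^a\|^2\lesssim\delta^2(\tau_1^{1/2}+o(1))$ on $0\le\tau\le\tau_1$. Letting $\tau_1\to0$ proves the theorem on $0\le\tau\le c_1$. We then repeat the argument with $\tau_1=c_1,2c_1,\dots$, each time with $\mathsf R_1=0$.
\end{proof}

\section{Discussion and open problems}

We have shown that strict hyperbolicity of the Whitham system, together with co-periodic stability, has nonlinear consequences on the whole line. It implies stability for times of order $\delta^{-2}$, and it implies the dispersive modulation equations, in the decoupled form \eqref{kdv}, on that time scale. No further spectral information has to be assumed. For KdV itself, the bound required in Theorem \ref{t:kdv} holds for all time, for perturbations of size $\delta$ in $H^2$, by \cite{BdR}. The limit \eqref{kdv} then holds for every $\tau_0$ without preparation of the data.

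Our results are not global in time, and we have not proved that $\delta^{-2}$ is optimal for general data. Heuristically it should be. Three resonant wave packets of length $L$ and $L^2$ norm $\delta$ have amplitude $\delta L^{-1/2}$ and overlap for a time of order $L$. They can exchange a fixed fraction of their energy once $L\simeq\delta^{-2}$. Whether this leads to growth depends on the interaction coefficients, which we have not computed.

Theorem \ref{t:long} is proved by compactness and gives no rate of convergence. Its arguments also do not cover modulations of amplitude one after the Whitham system has broken. A further question concerns a fixed, strongly localized perturbation multiplied by a small constant. Its natural time scale is longer than ours, and one expects \eqref{kdv} with Dirac masses as data. Finally, Section \ref{s:stab} uses little beyond a local conservation law for the energy and a gap between the velocities of its two signs. It would be interesting to know which other Hamiltonian systems have such a gap.

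\end{document}
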